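\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}

\title{The minimal spanning tree on expander graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be the minimal spanning tree of a $d$-regular expander on $n$ vertices with i.i.d.\ edge weights. We show that if $d$ exceeds a constant depending only on the spectral gap, then $M$ has diameter of order $n^{1/3}$ and each of its subsequential scaling limits is a compact real tree of Minkowski dimension $3$. These are the exponents of the complete graph. The degree may stay bounded, and the graph need not be transitive, random, or of large girth. We also show that bond percolation on every such graph has the scaling window of the Erd\H{o}s--R\'enyi random graph.
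\end{abstract}

\section{Introduction and main results}

The minimal spanning tree (MST) with i.i.d.\ weights is expected to have the same large-scale geometry on all sufficiently high-dimensional graphs. The model case is the complete graph on $n$ vertices. There the MST has diameter of order $n^{1/3}$, by a theorem of Addario-Berry, Broutin and Reed \cite{ABR}, and a scaling limit of Minkowski dimension $3$, by a theorem of Addario-Berry, Broutin, Goldschmidt and Miermont \cite{ABGM}.

Universality is well understood locally. On regular graphs of diverging degree, the MST converges locally to the root component of the wired minimal spanning forest on the Poisson-weighted infinite tree \cite{AS,AB,NT}. This tree has cubic volume growth \cite{AB,NT}, and Nachmias and Tang \cite{NT} proved that its spectral dimension is $3/2$ and its displacement exponent is $1/4$. See also \cite{AnSe,Mak}. Cubic growth continued up to the size of the graph would give diameter $n^{1/3}$, but a local limit carries no information at that scale. For the uniform spanning tree the analogous prediction, diameter $n^{1/2}$, is a theorem on all regular expanders \cite{MNS}. For the MST, the global mean-field results that we know of beyond the complete graph concern random graphs, such as the random $3$-regular graph \cite{ABS3}.

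The obstacle is near-critical percolation. On expanders, uniqueness of a linear-size component was proved in \cite{ABSt}, and the threshold for pseudo-random graphs was located in \cite{FKM}. Results at the scale of the critical window assume transitivity, together with a triangle condition \cite{BCHSS} or a girth condition \cite{Nac,HN}. On a general expander of bounded degree, short cycles can shift the critical point by much more than the width of the window, and the expected cluster size varies from vertex to vertex. In this paper we determine the window, and the diameter and dimension of the MST, from the spectral gap and the degree alone.

\subsection{Expanders and their minimal spanning trees}

Let $G=(V,E)$ be a simple $d$-regular graph on $n$ vertices and let $P$ be the transition matrix of its simple random walk. For $\gamma\in(0,1)$ we call $G$ a {\bf $\gamma$-expander} if all eigenvalues of $P$ but one have absolute value at most $1-\gamma$. Give the edges i.i.d.\ weights $U(e)$ with an atomless law, and let $M$ be the spanning tree of least total weight, equipped with its graph distance.

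The law of $M$ does not depend on the law of the weights, and we take them exponential with mean $d$. An edge is {\bf $t$-open} if $U(e)\le t$, which has probability $p_t=1-e^{-t/d}$. We call $t$ the {\bf level}, and the components of the $t$-open subgraph the {\bf $t$-clusters}.

\subsection{Main results}

\begin{theorem}\label{thm:diam}
For every $\gamma\in(0,1)$ there is $d_0=d_0(\gamma)$ with the following property. For every $\delta>0$ there is $A=A(\gamma,\delta)$ such that every $\gamma$-expander of degree $d\ge d_0$ satisfies
\[
\Pr\big[A^{-1}n^{1/3}\le \diam(M)\le An^{1/3}\big]\ge 1-\delta .
\]
\end{theorem}

This covers, for example, all non-bipartite Ramanujan graphs of a fixed large degree, and all expander sequences of diverging degree. In the next two theorems $(G_n)$ is any sequence of $\gamma$-expanders of degree at least $d_0(\gamma)$ whose number of vertices $n$ tends to infinity, and $M_n$ is the MST of $G_n$.

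\begin{theorem}\label{thm:dim}
The metric spaces $n^{-1/3}M_n$ are tight in the Gromov--Hausdorff topology. Every subsequential limit is almost surely a compact real tree of Minkowski dimension $3$.
\end{theorem}

We say that positive random variables $X_n$ are {\bf of order} $a_n$ if $\log(X_n/a_n)$ is tight.

\begin{theorem}\label{thm:window}
There are levels $t_c=t_c(G_n)\in[1/2,2]$ and a constant $c(\gamma)>0$ with the following property. Let $|\eps_n|\le c(\gamma)$ and let $\mathcal C_1$ be the largest cluster at level $t_c+\eps_n$.
\begin{enumerate}
\item[(a)] If $\eps_nn^{1/3}\to-\infty$, then $n^{-2/3}|\mathcal C_1|\to0$ in probability.
\item[(b)] If $\eps_nn^{1/3}$ is bounded, then $|\mathcal C_1|$ is of order $n^{2/3}$.
\item[(c)] If $\eps_nn^{1/3}\to\infty$, then $|\mathcal C_1|$ is of order $\eps_nn$.
\end{enumerate}
\end{theorem}

\begin{remark}
On a tree with $n$ vertices, the commute time of two vertices is $2(n-1)$ times their distance. So the maximal hitting time of simple random walk on $M_n$ is of order $n^{4/3}$. This is the fourth power of the diameter, in agreement with the displacement exponent of \cite{NT}.
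\end{remark}

\begin{remark}
We do not identify the limits in Theorem~\ref{thm:dim} with the tree of \cite{ABGM}. We also do not prove that the counting measure spreads over them, which would be needed for their spectral dimension. Our method does not apply to degrees below $d_0(\gamma)$.
\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec:prelim} treats subcritical percolation. The two-point function is nearly subharmonic, and the spectral gap forces nonnegative functions with this property to be nearly constant in $L^q$. This replaces transitivity and gives a weighted triangle condition on \emph{every induced subgraph} of $G$. It is a finite relative of the operator bounds used on nonamenable graphs by Schonmann \cite{Sch} and Hutchcroft \cite{HutL2}.

In Section~\ref{sec:growth} we raise the level and follow the clusters of a sparse random set of vertices, a version of the ghost field of \cite{AiBa}. Two statistics of the complement of these clusters obey a stable differential equation up to small errors, and this keeps the complement subcritical. Section~\ref{sec:high} deals with levels bounded away from $t_c$. In Section~\ref{sec:diam} we cut the MST into layers, as in \cite{ABR}, and prove Theorems~\ref{thm:diam} and~\ref{thm:dim} by a packing argument. Section~\ref{sec:window} proves Theorem~\ref{thm:window}.

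We choose $\eta>0$ small in terms of $\gamma$, put $\eps_*=(\eta/2)^{100}/3$, choose $\alpha>0$ small in terms of $\gamma$ and $\eps_*$, and set $d_0=\alpha^{-12}$. Positive constants $c,C$ may change at each occurrence. They depend only on $\gamma$ and on the parameters $k,\zeta$ where these appear. In Sections~\ref{sec:prelim} and~\ref{sec:growth} they do not depend on the choice of $\eta$ and $\alpha$. Theorem~\ref{thm:diam} is trivial for bounded $n$, so we always assume that $n$ is large.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and standard inequalities}

For $f:V\to\mathbb R$, the mean $\bar f$, the inner product $\ip{\cdot}{\cdot}$ and the norms $\|f\|_q$ refer to the uniform \emph{probability} measure on $V$. In particular $\|f\|_\infty\le n^{1/q}\|f\|_q$. Matrices act as usual, $Pf(x)=\sum_yP(x,y)f(y)$, and for $K\subseteq V$ we write $f(K)=\sum_{x\in K}f(x)$.

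Given $H\subseteq V$ and a level $t$, let $K_x$ be the $t$-cluster of $x$ in the subgraph induced by $H$, with $K_x=\emptyset$ if $x\notin H$. Put
\[
T(x,y)=T_{H,t}(x,y)=\Pr[y\in K_x],\qquad h=T\one,\qquad \chi=\chi(H,t)=\bar h .
\]
The matrix $T$ is symmetric, $h(x)=\E|K_x|$, and $\overline{Tf}=\ip fh$. The BK inequality gives, for $f\ge0$ and $K\subseteq H$,
\begin{gather}
Tf\le f+tPTf, \label{eq:step}\\
\Pr[y,z\in K_x]\le\sum_vT(x,v)T(v,y)T(v,z), \label{eq:tree}\\
0\le T(x,y)-T_{H\setminus K,t}(x,y)\le\sum_{v\in K}T(x,v)T(v,y). \label{eq:remove}
\end{gather}

We also use the relative entropy bound of Dewan and Muirhead \cite{DM}, in the form given by Hutchcroft \cite{HutTri}. Let $0\le s\le t$ with $t\in[1/2,2]$, and let $A$ be an event determined by the states of the edges of $H$ touching $K_x$. With subscripts indicating the level,
\begin{equation}\label{eq:entropy}
\Pr_t[A]\le 2\Pr_s[A]+C(t-s)^2h_s(x).
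\end{equation}
No transitivity is needed here. Reveal the edges touching $K_x$ one at a time. The relative entropy of the transcript at level $s$ with respect to level $t$ is at most $d\,h_s(x)(p_t-p_s)^2/(p_t(1-p_t))$, and it is at least $(\sqrt{\Pr_t[A]}-\sqrt{\Pr_s[A]})^2$.

Finally, Prim's algorithm started at $x$ grows a subtree of $M$ by repeatedly adding the lightest edge leaving the current tree. It exhausts the $t$-cluster of $x$ before leaving it. Thus every $t$-cluster of $G$ is spanned by a $t$-open subtree of $M$.

\subsection{Delocalization}

\begin{lemma}\label{lem:deloc}
Let $t\le1+\eta$ and let $f,g\ge0$ satisfy $g\le f+tPg$.
\begin{enumerate}
\item[(a)] For $2\le q\le100$ we have $\|g\|_q\le C(\|f\|_q+\bar g)$.
\item[(b)] If $\|f\|_{100}\le\eta\bar g$, then $\|g-\bar g\|_6\le C\eta^c\,\bar g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Interpolating between $L^2$ and $L^\infty$ gives $\|P^kg-\bar g\|_q\le2(1-\gamma)^{2k/q}\|g\|_q$. Choose $k=k(\gamma)$ with $2(1-\gamma)^{k/50}\le1/4$, and $\eta$ so small that $(1+\eta)^k\le2$. Iterating the hypothesis gives $g\le2\sum_{j<k}P^jf+2P^kg$. Hence
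\[
\|g\|_q\le2k\|f\|_q+2\bar g+\tfrac12\|g\|_q,
\]
which proves (a).

For (b) put $\sigma=\|g-\bar g\|_2$. Since $\bar g\le\|Pg\|_2$, we have $\|g\|_2\le(1+2\eta)\|Pg\|_2$, and so
\[
\bar g^2+\sigma^2\le(1+2\eta)^2\big(\bar g^2+(1-\gamma)^2\sigma^2\big).
\]
Therefore $\sigma^2\le C\eta\bar g^2$. Now interpolate with the bound $\|g\|_{100}\le C\bar g$ from (a).
\end{proof}

By \eqref{eq:step} the lemma applies to $g=Tf$. Thus, for every $H$, every $t\le1+\eta$, every $f\ge0$ and $2\le q\le100$,
\begin{equation}\label{eq:norms}
\|h\|_q\le C(1+\chi),\qquad \|Tf\|_q\le C\|f\|_q+C(1+\chi)\|f\|_2 .
\end{equation}

\subsection{The triangle diagram}

Call $(H,t)$ {\bf admissible} if $t\le1+\eta$ and $\chi(H,t)\le\alpha n^{1/3}$. Admissibility is preserved when $H$ or $t$ decreases. For $g_1,g_2,g_3\ge0$ define
\[
\nabla(g_1,g_2,g_3)=\frac1n\sum_{x,y,z}g_1(x)g_2(y)g_3(z)\,T(x,y)\,T(x,z)\,(PT)(y,z).
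\]

\begin{lemma}\label{lem:triangle}
If $(H,t)$ is admissible, then
\[
\nabla(g_1,g_2,g_3)\le C\alpha^3\prod_{i=1}^3\|g_i\|_6
\qquad\text{and}\qquad
\max_x\,(TPT)(x,x)\le C\alpha^3 .
\]
\end{lemma}

\begin{proof}
Put $\tau=1+\eta$ and $L=\lceil\gamma^{-1}\log n\rceil$. The entries of $P^L$ are at most $2/n$, and for small $\eta$ we have $L\tau^L\le n^{1/100}$. Let $R(x,y)$ be the probability that $x$ and $y$ are joined in $H$ by an open simple path with at least $L$ edges, and let $B=\sum_{k<L}(\tau P)^k$. Counting paths and using BK, we have entrywise
\[
R\le T\le B+R,\qquad R\le\tau^LP^LT,\qquad R\le\tau^LP^L+\tau PR .
\]
By \eqref{eq:norms}, $\|h\|_\infty\le Cn^{1/3+1/100}$. This bounds the row and column sums of $R$, while those of $B$ are at most $n^{1/100}$. The entries of $R$ are at most $2\tau^L\|h\|_\infty/n\le Cn^{-2/3+2/100}$. Replace each $T$ in $\nabla$ by $B+R$ and expand.

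We begin with the term containing three factors $R$. Lemma~\ref{lem:deloc}(a), applied to $nR(\cdot,y)$, gives $\|nR(\cdot,y)\|_6\le C(\tau^L+h(y))$. Hence $nR$, and so also $nPR$, has norm at most $C(\tau^L+\chi)$ in $L^6(V^2)$. By H\"older's inequality on $V^3$, this term is at most $Cn^{-1}(\tau^L+\chi)^3\prod_i\|g_i\|_6$.

Each other term has the form $n^{-1}\sum_{x,y,z} g_1(x)g_2(y)g_3(z)J(x,y,z)$. If the sum of $J$ over any two of its variables is at most $\theta$, then H\"older's inequality bounds the term by $\theta\prod_i\|g_i\|_3$. These sums are diagonal entries of products of $P$ with three matrices from $\{B,R\}$. If both $B$ and $R$ occur, we bound one $R$ by its largest entry and the other factors by their row and column sums. This gives $\theta\le Cn^{-1/3+4/100}$. If only $B$ occurs, we use $P(x,x)=0$ and the spectral bound $P^{k+2}(x,x)\le1/n+(1-\gamma)^k/d$ to get
\[
(PB^3)(x,x)\le\sum_{k<3L}(k+1)^2\tau^kP^{k+1}(x,x)\le\frac Cd+\frac{C(L\tau^L)^3}n .
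\]
Since $n>d\ge\alpha^{-12}$, the first assertion follows. The same entrywise bounds give $(TPT)(x,x)\le C/d+Cn^{-1/3+3/100}$, which is the second.
\end{proof}

\begin{lemma}\label{lem:flux}
If $(H,t)$ is admissible and $x\in H$, then
\[
t\,(TP\one_{V\setminus H})(x)\ge1+(t-1-C\alpha^3)\,h(x).
\]
\end{lemma}

\begin{proof}
Explore $K_x$, testing only edges that join a discovered vertex to an undiscovered vertex of $H$. Exactly $|K_x|-1$ tested edges are open, and every edge from $K_x$ to $H\setminus K_x$ is tested. Therefore
\[
h(x)-1\ge dp_t\Big(h(x)-\E\sum_{y,z\in K_x}P(y,z)-(TP\one_{V\setminus H})(x)\Big).
\]
By \eqref{eq:tree} and Lemma~\ref{lem:triangle}, the expectation is at most $\sum_vT(x,v)(TPT)(v,v)\le C\alpha^3h(x)$. It remains to note that $t-C/d\le dp_t\le t$.
\end{proof}

For $H=V$ the left side vanishes, so $(V,t)$ can be admissible only if $t\le1+C\alpha^3<1+\eta$. Following \cite{BCHSS}, we define $t_c$ by
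\[
\chi(V,t_c)=\alpha n^{1/3}.
\]
Then $t_c\le1+C\alpha^3$. In the other direction, averaging \eqref{eq:step} with $f=\one$ gives
\begin{equation}\label{eq:lowt}
t\ge1-1/\chi(V,t).
\end{equation}

The next lemma is the differential inequality of Aizenman and Newman \cite{AN}, with weights. For $f\ge0$ let
\[
\pi_f(x)=\sum_yP(x,y)\,\E\big[f(K_x)\,|K_y|\,;\ y\notin K_x\big].
\]
Since each closed edge opens at rate $1/d$, we have $\partial_t\ip fh=\overline{\pi_f}$.

\begin{lemma}\label{lem:deriv}
We have $\pi_f\le Tf\cdot Ph$ and $\overline{\pi_f}\ge\ip{Tf}{Ph}-\nabla(Tf,\one,h)$. If $(H,t)$ is admissible, then
\begin{equation}\label{eq:down}
\chi(H,s)\le\frac{10}{t-s}\qquad\text{for }0\le s<t .
\end{equation}
Moreover, there is $c_0>0$ such that for all $H$, all $X\ge1$ and all $t\le t'\le1+\eta$,
\begin{equation}\label{eq:up}
\chi(H,t)\le X\ \text{ and }\ t'-t\le c_0/X\qquad\text{imply}\qquad\chi(H,t')\le2X .
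\end{equation}
\end{lemma}

\begin{proof}
Conditioning on $K_x$ gives $\pi_f(x)=\E[f(K_x)\,(PT_{H\setminus K_x,t}\one)(x)]$. So by \eqref{eq:remove},
\[
0\le Tf(x)Ph(x)-\pi_f(x)\le\sum_z\E[f(K_x);z\in K_x]\,(PT)(x,z)\,h(z).
\]
Applying \eqref{eq:tree} and averaging over $x$ proves the first assertion.

Take $f=\one$. By \eqref{eq:norms} we have $\partial_t\chi\le\|h\|_2^2\le C(1+\chi)^2$, which gives \eqref{eq:up}. By \eqref{eq:step} we have $t\ip h{Ph}\ge\|h\|_2^2-\chi\ge\chi^2-\chi$. Together with Lemma~\ref{lem:triangle}, this shows that $\partial_t\chi\ge\chi^2/5$ at every admissible pair with $\chi\ge2$. Integrating gives \eqref{eq:down}.
\end{proof}

\subsection{Subcritical clusters}

The proof of part (b) below combines \eqref{eq:entropy} with submultiplicativity, as is done for one-arm estimates in \cite{EGPS}. We need it for all simple paths, since paths of $M$ need not be geodesics of their clusters.

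\begin{lemma}\label{lem:sub}
Let $(H,t)$ be admissible with $t\ge1/2$, let $X\ge1+\chi$, and let $k,\ell\ge1$.
\begin{enumerate}
\item[(a)] We have $n^{-1}\sum_x\E|K_x|^k\le C\,(X+n^{1/100})^{2k-1}$.
\item[(b)] The probability that $H$ contains an open simple path with at least $\ell$ edges is at most $Cn\ell^{-3}(X/\ell)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tree-graph inequality \cite{AN} bounds $x\mapsto\E|K_x|^k$ by a sum of functions indexed by rooted binary trees with $k$ labelled leaves. A leaf gives $h$, and a tree whose two subtrees give $g_1,g_2$ gives $T(g_1g_2)$. By \eqref{eq:norms},
\[
\|T(g_1g_2)\|_{100}\le C\,(n^{1/100}+X)\,\|g_1\|_{100}\|g_2\|_{100},
\]
and (a) follows by induction.

For (b), let $a_\ell(x)$ be the probability that an open simple path with $\ell$ edges starts at $x$. Cutting a path with $2\ell$ edges at any $k$ of its first $\ell$ vertices, BK gives $\binom\ell k a_{2\ell}\le T^ka_\ell$. Hence, by \eqref{eq:norms},
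\begin{equation}\label{eq:submult}
\|a_{2\ell}\|_2\le C\big((1+\chi)/\ell\big)^k\|a_\ell\|_2 .
\end{equation}
Apply this with $k=1$ at the level $s=t-\lambda/\ell$, where $\lambda$ is a large constant and $\ell\ge2\lambda$. By \eqref{eq:down} the factor on the right is then at most $1/8$. Using \eqref{eq:entropy} to return to level $t$, we get
\[
\|a_{2\ell}\|_2\le\tfrac14\|a_\ell\|_2+C/\ell .
\]
Thus $\|a_\ell\|_2\le C/\ell$ for all $\ell$, and \eqref{eq:submult} improves this to $C\ell^{-1}(X/\ell)^k$. A path with $3\ell$ edges has at least $\ell$ vertices that each start two edge-disjoint open simple paths with $\ell$ edges. By BK and Markov's inequality, such a path exists with probability at most $n\|a_\ell\|_2^2/\ell$.
\end{proof}

\section{Growth through the critical window}\label{sec:growth}

Fix a scale $r$ with
\[
n^{3/10}\le r\le\alpha n^{1/3}/4,\qquad\text{and put}\qquad N=n/r^3 .
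\]
Let $t_0<t_c$ be the level with $\chi(V,t_0)=r$. For $t\ge t_0$ put $\eps_t=1/r+t-t_0$, and let $t_*$ be the level with $\eps_{t_*}=\eps_*$. By \eqref{eq:lowt},
\begin{equation}\label{eq:tstar}
t_0\ge1-1/r\qquad\text{and}\qquad1+\eps_*/2\le t_*\le1+\eta/2 .
\end{equation}

Give each vertex a Poisson clock, independent of the weights and of the other clocks. Its rate $\rho_t$ is $2/r$ when $t\ge t_0$ and $\eps_t<400/r$, and is zero otherwise. A vertex whose clock ever rings is a {\bf seed}. Each vertex is a seed with probability at most $800/r^2$. Let $S_t$ be the union of the $t$-clusters of $G$ that contain a vertex whose clock has rung by time $t$. Put $H_t=V\setminus S_t$, and let $\mathcal F_t$ be generated by $(S_s)_{s\le t}$. Note that $S_{t_0}=\emptyset$.

\begin{proposition}\label{prop:growth}
With probability at least $1-C/N$, for all $t\in[t_0,t_*]$ we have
\[
\chi(H_t,t)\le2/\eps_t\qquad\text{and}\qquad|S_t|\le3\eps_tn,
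\]
and also $|S_t|\ge\eps_tn$ if $\eps_t\ge3/r$.
\end{proposition}

Given $\mathcal F_t$, the weights inside $H_t$ have their original law, the weights of the edges between $S_t$ and $H_t$ are conditioned to exceed $t$, and no clock in $H_t$ has rung. Thus $(S_t)$ is a Markov jump process. Use the notation of Section~\ref{sec:prelim} for the pair $(H_t,t)$, and put
\[
f=\rho_t+P\one_{S_t},\qquad g=Tf,\qquad u=\bar g=\ip fh .
\]
A set $K$ is added to $S_t$ at rate $\nu(\{K\})$, where $\nu=\sum_{x\in H_t}f(x)\Pr[K_x\in\cdot\,]$. By the definition of $T$ and by \eqref{eq:tree},
\begin{equation}\label{eq:nu}
\nu(y\in K)=g(y),\qquad\nu(y,z\in K)\le\sum_xg(x)T(x,y)T(x,z).
\end{equation}
We follow $u$ and the two quantities
\[
X=\eps_t\chi,\qquad Z=\frac{|S_t|}{\eps_tn}.
\]
Initially $(u,X,Z)=(2,1,0)$. The drift of one of these processes is its time derivative between jumps plus the $\nu$-integral of its jump.

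\begin{lemma}\label{lem:drift}
Suppose that $t\in[t_0,t_*]$ and
\begin{equation}\label{eq:region}
1\le u\le3,\qquad1/2\le X\le2,\qquad Z\le3 .
\end{equation}
Then the drifts of $u$, $X$ and $Z$ are
\[
u\chi\,(2-u+e_1),\qquad\chi\,\big(1-X(u-1)+e_2\big),\qquad(u-Z)/\eps_t,
\]
with $|e_1|,|e_2|\le1/100$. The $\nu$-integrals of their squared jumps are at most $C\eps_t^{-4}/n$.
\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Stop the process at $t_*$ or when \eqref{eq:region} first fails. Each of $u,X,Z$ is the sum of its initial value, its integrated drift and a martingale. The only exception is that $u$ also drops by $2\chi/r\le1/100$ when the clocks are switched off. The martingales have variance at most
\[
\frac Cn\int_{t_0}^{t_*}\eps_t^{-4}\,dt\le\frac CN .
\]
By Doob's inequality, with probability at least $1-C/N$ all three stay within $0.01$ of zero. We work on this event, and write $\tilde u,\tilde X,\tilde Z$ for the processes with their martingales subtracted. These are continuous, apart from the single drop of $\tilde u$.

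When $|\tilde u-2|>0.02$, the drift of $u$ points towards $2$. Hence $|\tilde u-2|\le0.03$ and $|u-2|\le0.04$. Given this, the drift of $X$ points towards $1$ when $|X-1|>0.06$, and hence $|X-1|\le0.08$. Finally, the derivative of $\eps_t\tilde Z$ is $u-Z+\tilde Z\in[1.95,2.05]$. So $Z\le2.06$, and $Z\ge1$ once $\eps_t\ge3/r$.

These bounds hold up to and including the stopping time, and they place the process in the interior of the region \eqref{eq:region}. So it is not stopped before $t_*$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
We write $a\approx b$ if $|a/b-1|\le C\eta^c$. The pair $(H_t,t)$ is admissible because $\chi\le2r$, and $t\approx1$ by \eqref{eq:tstar}. Also $\eta\chi\ge1$ and
\[
\|f\|_{100}\le2/r+(3\eps_*)^{1/100}\le\eta u .
\]
By Lemma~\ref{lem:deloc}, the functions $h/\chi$, $Ph/\chi$ and $g/u$ are bounded by $C$ in $L^{100}$ and lie within $C\eta^c$ of $\one$ in $L^6$. Let $f'$ denote either $\one$ or $f$. Put $g'=Tf'$ and $u'=\ip{f'}h$, so that $u'$ is $\chi$ or $u$, respectively. There are three contributions to the drift.

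\emph{Raising the level.} By Lemmas~\ref{lem:deriv} and~\ref{lem:triangle},
\begin{equation}\label{eq:raise}
\partial_tu'=\overline{\pi_{f'}}\approx u'\chi .
\end{equation}

\emph{Removing $K$ from $H_t$.} Put $h^K=T_{H_t\setminus K,t}\one$ and $D_{f'}(K)=\ip{f'}{h-h^K}$. We claim that
\begin{equation}\label{eq:loss}
\int D_{f'}\,d\nu\approx uu'\chi .
\end{equation}
By \eqref{eq:remove} we have $0\le D_{f'}(K)\le(g'h)(K)/n$. The right side has integral $\ip g{g'h}\approx uu'\chi$.

For the lower bound fix $K$ and $v,w\in H_t$. Let $Y$ be the number of open pivotal edges for the connection from $v$ to $w$ whose endpoint on the side of $v$ lies in $K$. If $Y\ge1$, then deleting $K$ destroys the connection. Moreover $\one_{Y\ge1}\ge Y-\binom Y2$. Opening or closing the pivotal edge gives
\[
\sum_{v,w}f'(v)\,\E Y=\frac{dp_t}{1-p_t}\,\pi_{f'}(K)\ge t\,\pi_{f'}(K).
\]
Two such edges have distinct endpoints $y,z\in K$ on the side of $v$. For $y\ne z$ we have $T(y,z)\le t(PT)(y,z)$. So BK gives
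\[
\sum_{v,w}f'(v)\,\E\binom Y2\le t\sum_{y,z\in K}g'(y)(PT)(y,z)h(z).
\]
Integrating with the help of \eqref{eq:nu},
\[
\int D_{f'}\,d\nu\ge t\ip g{\pi_{f'}}-t\nabla(g,g',h).
\]
We have $\|\pi_{f'}\|_2\le\|g'\|_4\|h\|_4\le Cu'\chi$, and hence $\ip g{\pi_{f'}}\approx u\,\overline{\pi_{f'}}$. Now \eqref{eq:raise} and Lemma~\ref{lem:triangle} give \eqref{eq:loss}.

\emph{Adding $K$ to $S_t$.} This adds $P\one_K$ to $f$, and so increases $u$ by $F(K)=\ip{P\one_K}{h^K}$. By \eqref{eq:remove},
\[
0\le(Ph)(K)-nF(K)\le\sum_{y,z\in K}(PT)(y,z)h(z).
\]
Thus $\int F\,d\nu$ is within $\nabla(g,\one,h)$ of $\ip g{Ph}$, and $\int F\,d\nu\approx u\chi$.

The jumps of $u$, $X$ and $Z$ are $F(K)-D_f(K)$, $-\eps_tD_{\one}(K)$ and $|K|/(\eps_tn)$. Also $\int|K|\,d\nu=nu$. Combining the estimates above gives the three drifts when $\eta$ is small. Finally, each jump has absolute value at most $C\chi\,\psi(K)/n$, where
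\[
\psi=1+h^2/\chi^2+(Ph+gh)/\chi
\]
satisfies $\|\psi\|_4\le C$. By \eqref{eq:nu} and \eqref{eq:norms} we have $\int\psi(K)^2d\nu\le n\ip g{(T\psi)^2}\le Cn\chi^2$. This gives the last assertion.
\end{proof}

\section{The remaining levels}\label{sec:high}

Lemma~\ref{lem:deloc} is not available at levels above $1+\eta$. There we argue differently, and we can afford to lose small powers of $n$. Throughout this section we condition on $\mathcal F_{t_*}$, write $S=S_{t_*}$ and $H=H_{t_*}$, and assume that
\[
\chi(H,t_*)\le2/\eps_*\qquad\text{and}\qquad|S|\ge\eps_*n .
\]
For $s\ge t_*$, the set $S_s$ is the union of the $s$-clusters meeting $S$.

\begin{proposition}\label{prop:high}
There are deterministic levels $t_*=s_0<\dots<s_L$ such that the following holds with conditional probability at least $1-C/n$. We have $S_{s_L}=V$, and the sizes of the largest $s_{i+1}$-clusters of $H_{s_i}$, for $0\le i<L$, sum to at most $n^{1/4}$.
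\end{proposition}

By \eqref{eq:up} there is a constant $\Delta>0$ such that $(H,t_*+2\Delta)$ is admissible and $\chi(H,t_*+2\Delta)\le4/\eps_*$. Put
\[
t'=t_*+\Delta,\qquad b=n^{3/100},\qquad\kappa=n^{1/10}.
\]
By Lemma~\ref{lem:sub}(a) with $k$ large, outside an event of probability $n^{-100}$ every $(t_*+2\Delta)$-cluster of $H$ has at most $b$ vertices.

For $I\subseteq H$ and $y\in H\setminus I$, let $\varphi_I(y)$ be the probability that the $t'$-cluster of $y$ in $H\setminus I$ is joined to $S$ by a $t'$-open edge. For $y\in S$ put $\varphi_I(y)=1$. As long as $y\notin I$, this quantity is nonincreasing in $I$.

\begin{lemma}\label{lem:escape}
There is $c_1>0$ such that for every $I\subseteq H$ with $|I|\le\kappa$,
\[
\sum_{x\in I,\ y\notin I}P(x,y)\varphi_I(y)\ge c_1|I|/b .
\]
\end{lemma}

\begin{proof}
Let $T=T_{H\setminus I,t'}$ and $\psi=\one_I+t'TP\one_I$. By \eqref{eq:step}, outside $I$ we have $\psi\le t'P\psi$, and hence $\psi(\psi-P\psi)\le\eta\psi^2$. The spectral gap therefore gives
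\[
\ip{\one_I}{P(\one-\psi)}\ge\ip\psi{\psi-P\psi}-\eta\|\psi\|_2^2
\ge(\gamma-\eta)\|\psi\|_2^2-\gamma\bar\psi^2\ge\frac{\gamma|I|}{4n}.
\]
In the last step we used $\|\psi\|_2^2\ge|I|/n$ and $\bar\psi\le(1+2\|h\|_\infty)|I|/n\le Cn^{1/100}|I|/n$.

Since $t'-1\ge\eps_*/2$ and $\alpha$ is small, Lemma~\ref{lem:flux} gives $t'TP\one_S+t'TP\one_I\ge1$ on $H\setminus I$. Thus $\one-\psi\le\one_S+t'TP\one_S$ everywhere, and so
\begin{equation}\label{eq:escape}
\sum_{x\in I}P(\one_S+t'TP\one_S)(x)\ge\gamma|I|/4 .
\end{equation}
A given cluster $K$ is joined to $S$ at level $t'$ with probability $1-\exp(-\Delta\,(P\one_S)(K))$. This is at least $c\,(P\one_S)(K)/b$ if $|K|\le b$. Hence $\varphi_I\ge c\,TP\one_S/b-n^{-99}$ on $H\setminus I$, and the lemma follows from \eqref{eq:escape}.
\end{proof}

\begin{lemma}\label{lem:small}
For each $s\ge t_*$, with probability at least $1-n^{-90}$ every $s$-cluster disjoint from $S$ has at most $\kappa$ vertices.
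\end{lemma}

\begin{proof}
We may assume that $s\ge t_*+2\Delta$. Fix $x\in H$. We explore its $s$-cluster one $t'$-cluster at a time, and declare \emph{success} when a connection to $S$ is found.

Initially $I$ is the $t'$-cluster of $x$ in $H$, and we succeed if a $t'$-open edge joins it to $S$. At each later step, choose an untested edge leaving $I$ whose outer endpoint $y$ maximizes $\varphi_I(y)$, and test whether it is $s$-open. Suppose it is. If $y\in S$, we succeed. Otherwise we reveal the $t'$-cluster of $y$ in $H\setminus I$. We succeed if a $t'$-open edge joins this cluster to $S$, and add it to $I$ if not. We stop at a success, when $|I|>\kappa$, or when no untested edge leaves $I$.

Before a success, the untested edges leaving $I$ are conditioned only to be $t'$-closed, and the exploration has revealed nothing about edges disjoint from $I$. So a tested edge is open with probability $\bar p=1-e^{-(s-t')/d}\ge c/d$, and an open test succeeds with probability $\varphi_I(y)$. Let $\Lambda$ be the sum of $\bar p\,\varphi_I(y)$ over the steps made so far. Then $e^\Lambda\one_{\{\text{no success}\}}$ is a supermartingale.

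Suppose that $|I|$ exceeds $\kappa$ without a success, and that all $t'$-clusters of $H$ have at most $b$ vertices. Consider the steps that start with $\kappa/2\le|I|\le\kappa$. There are two cases.
\begin{enumerate}
\item[(a)] In each of these steps $\varphi_I(y)\ge c_1/(2b)$. At least $\kappa/(3b)$ of them test an open edge, and none succeeds. This has probability at most $e^{-c\kappa/b^2}$.
\item[(b)] In one of these steps $\varphi_I(y)<c_1/(2b)$. By the choice of $y$ and Lemma~\ref{lem:escape}, the values of $\varphi_I$ on the already tested edges leaving $I$ sum to at least $c_1d|I|/(2b)$. These values were at least as large when the edges were tested, so $\Lambda\ge c\kappa/b$. This has probability at most $e^{-c\kappa/b}$.
\end{enumerate}
A union bound over $x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Put $s_i=t_*+i/(10\kappa)$ and $L=\lceil C_1\kappa\log n\rceil$. By the spectral gap, every $W\subseteq H$ has at least $\gamma d|W|(1-|W|/n)\ge\gamma\eps_*d|W|$ boundary edges. For $C_1$ large, they are all $s_L$-closed with probability at most $n^{-3|W|}$. Summing over nonempty $W$ shows that $S_{s_L}=V$ with probability at least $1-C/n$.

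Now condition on the set of $s_i$-open edges, and suppose that the conclusion of Lemma~\ref{lem:small} holds at level $s_i$. Each $s_i$-cluster in $H_{s_i}$ has at most $d\kappa$ boundary edges. These open by level $s_{i+1}$ independently, each with probability at most $1/(10d\kappa)$. Compare with a binomial branching process of mean $1/10$. With probability at least $1-n^{-90}$, every $s_{i+1}$-cluster of $H_{s_i}$ consists of at most $\log^2n$ such clusters. The sum in the proposition is then at most $L\kappa\log^2n\le n^{1/4}$.
\end{proof}

\section{Diameter and dimension}\label{sec:diam}

We keep the notation $r,N,t_0$ of Section~\ref{sec:growth} and fix $\zeta\in(0,1/10]$. The choice of $d_0$ does not depend on $\zeta$.

\subsection{Upper bound}

Put $m=\lceil10^{-4}r^2N^{-\zeta}\rceil$. Let $I_x$ be the subtree of $M$ formed by the first $m$ vertices of Prim's algorithm started at $x$. It depends on the weights but not on the seeds.

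\begin{proposition}\label{prop:upper}
With probability at least $1-C/N$, every $I_x$ has diameter at most $CrN^\zeta$, and every family of pairwise disjoint trees $I_x$ has at most $CN^{1+3\zeta}$ members.
\end{proposition}

The proof has three steps.
\begin{enumerate}
\item[(a)] We cut $V$ into layers according to the level at which a vertex joins $S_t$, and bound the clusters in each layer.
\item[(b)] If $I_x$ contains no seed, then it meets a single cluster in each layer. So it has small diameter, and half of it lies in the first few layers, which are small.
\item[(c)] We average over the seeds to treat all $x$ at once.
\end{enumerate}

\begin{proof}
(a) By \eqref{eq:up}, we can choose deterministic levels $t_0<t_1<\dots<t_J=t_*$ such that the numbers $\eps_j:=\eps_{t_j}$ form a geometric sequence with ratio between $1+c$ and $2$, and such that $\chi(H_{t_j},t_j)\le2/\eps_j$ implies $\chi(H_{t_j},t_{j+1})\le4/\eps_j$. Continue this sequence with the levels of Proposition~\ref{prop:high}. For $j<J$ put
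\[
N_j=\eps_j^3n,\qquad\ell_j=\eps_j^{-1}N_j^\zeta,\qquad m_j=(\eps_j^{-1}+n^{1/100})^2N_j^\zeta .
\]
Let $\mathcal G$ be the event that the conclusions of Propositions~\ref{prop:growth} and~\ref{prop:high} hold and that, for every $j<J$, each $t_{j+1}$-cluster of $H_{t_j}$ has at most $m_j$ vertices and no open simple path with more than $\ell_j$ edges.

Given $\mathcal F_{t_j}$, the weights in $H_{t_j}$ have their original law. On the event $\chi(H_{t_j},t_j)\le2/\eps_j$ we may therefore apply Lemma~\ref{lem:sub} to $(H_{t_j},t_{j+1})$. A cluster with more than $m_j$ vertices contributes more than $m_j^{k+1}$ to $\sum_x|K_x|^k$. So, with $k\ge2/\zeta$, the condition for $j$ fails with conditional probability at most $CN_j^{1-\zeta k}\le C/N_j$. Summing over $j$ gives $\Pr[\mathcal G^c]\le C/N$.

(b) Suppose that $\mathcal G$ holds and that $I_x$ contains no seed. Let $v$ be the first vertex of $I_x$ in $S_t$, if there is one. If $v\ne x$, it was added through an edge of weight greater than $t$, so all edges leaving the previous tree have weight greater than $t$. The $t$-cluster of $v$ contains a seed, so $I_x$ does not exhaust it. Hence all later vertices of $I_x$ lie in this cluster, and each is attached by a $t$-open edge to $v$ or to a vertex added after $v$.

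It follows that $I_x\cap(S_{t_{j+1}}\setminus S_{t_j})$, if nonempty, is a $t_{j+1}$-open subtree of $I_x$ contained in $H_{t_j}$. These subtrees partition $I_x$. Therefore
\[
\diam(I_x)\le\sum_{j<J}(\ell_j+1)+n^{1/4}\le CrN^\zeta .
\]
Let $j_0$ be the first index with $\eps_{j_0}r\ge C_2N^{2\zeta}$. We have $j_0<J$ because $N\le n^{1/10}$. If the constant $C_2$ is large, then
\[
|I_x\setminus S_{t_{j_0}}|\le\sum_{j_0\le j<J}m_j+n^{1/4}
\le Cr^2N^\zeta(\eps_{j_0}r)^{-2+3\zeta}+2n^{1/4}\le m/2 .
\]

(c) By Markov's inequality, with probability at least $1-C/N$ the weights satisfy $\Pr[\mathcal G\mid U]\ge3/4$. Fix such weights. For each $x$, the tree $I_x$ contains a seed with conditional probability at most $800m/r^2\le1/4$. So the hypotheses of (b) hold with conditional probability at least $1/2$. In particular the diameter bound holds for every $x$.

Define a measure on $V$ by $\mu(v)=\Pr[\mathcal G,\ v\in S_{t_{j_0}}\mid U]$. By (b), $\mu(I_x)\ge m/4$ for every $x$. On the other hand, $\mu(V)\le3\eps_{j_0}n\le CN^{2\zeta}n/r$. So a disjoint family has at most $4\mu(V)/m\le CN^{1+3\zeta}$ members.
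\end{proof}

\subsection{Lower bound}

Let $\mathcal K$ be the cluster in $G$ of a uniformly random vertex. For $0\le\eps\le1/2$ and $j\ge1$,
\begin{equation}\label{eq:tail}
\Pr_{t_c+\eps}\big[|\mathcal K|\ge j\big]\le C(\eps+j^{-1/2}).
\end{equation}
To see this, apply \eqref{eq:entropy} with $s=t_c-(\eps+j^{-1/2})/2$, and then use Markov's inequality at level $s$ and \eqref{eq:down}.

\begin{proposition}\label{prop:lower}
With probability at least $1-CN^{-\zeta}$, at least $cN^{1-\zeta}$ of the $t_0$-clusters have both at least $cr^2$ vertices and intrinsic diameter at least $rN^{-\zeta}$.
\end{proposition}

\begin{proof}
At level $t_0$ we have $\E|\mathcal K|=r$, and $\E|\mathcal K|^2\le Cr^3$ by Lemma~\ref{lem:sub}(a). Call a cluster large if it has at least $c_2r^2$ vertices. By \eqref{eq:tail}, if $c_2$ is small then the other clusters contribute at most $r/2$ to $\E|\mathcal K|$. So by Cauchy--Schwarz the number $Y$ of vertices in large clusters satisfies $\E Y\ge cn/r$. By BK, $\mathrm{Var}(Y)\le\sum_{x,y}T(x,y)=nr$. Hence $Y\ge cn/r$ with probability at least $1-C/N$.

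Put $\ell=rN^{-\zeta}$ and $s=t_0-1/\ell$. Given the $t_0$-open edges, an open path with at most $\ell$ edges is $s$-open with probability at least $(s/t_0)^\ell\ge c$. So by \eqref{eq:down}, the expected number of pairs at intrinsic distance at most $\ell$ is at most $Cn\chi(V,s)\le Cn\ell$. The expected number of vertices in large clusters of diameter at most $\ell$ is therefore at most $Cn\ell/r^2=CN^{-\zeta}n/r$.

Thus, with probability at least $1-CN^{-\zeta}$, at least $cn/r$ vertices lie in large clusters of diameter greater than $\ell$. By Lemma~\ref{lem:sub}(a), with probability at least $1-C/N$ no cluster has more than $r^2N^\zeta$ vertices. The proposition follows.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:diam} and~\ref{thm:dim}}

On the event of Proposition~\ref{prop:upper}, vertices at distance more than $2CrN^\zeta$ in $M$ have disjoint trees $I_x$. Taking a maximal set of vertices separated in this way, we find that
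\begin{equation}\label{eq:cover}
M\text{ is covered by }CN^{1+3\zeta}\text{ balls of radius }CrN^\zeta .
\end{equation}
Since $M$ is connected, this gives $\diam(M)\le CrN^{1+4\zeta}$.

On the event of Proposition~\ref{prop:lower}, the tree $M$ contains $cN^{1-\zeta}$ disjoint paths of length at least $\ell=rN^{-\zeta}$. Root $M$ anywhere. Each of these paths has an endpoint at least $\ell/2$ below its highest vertex, and disjointness forces these endpoints to be at distance at least $\ell/2$ from one another. So
\begin{equation}\label{eq:pack}
M\text{ contains }cN^{1-\zeta}\text{ points at mutual distance at least }rN^{-\zeta}/2 .
\end{equation}

For each fixed large $N$, the scale $r=(n/N)^{1/3}$ is allowed once $n$ is large, and both \eqref{eq:cover} and \eqref{eq:pack} hold with probability at least $1-CN^{-\zeta}$. Taking $\zeta=1/10$ and $N$ large in terms of $\delta$ proves Theorem~\ref{thm:diam}.

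After distances are divided by $n^{1/3}$, the radius in \eqref{eq:cover} is $CN^{-1/3+\zeta}$ and the separation in \eqref{eq:pack} is $N^{-1/3-\zeta}/2$. So the diameter and the covering number at each fixed radius are tight. Gromov's compactness criterion \cite[Theorem 7.4.15]{BBI} gives tightness of the spaces, and their limits are compact real trees. The rescaled properties \eqref{eq:cover}, with closed balls, and \eqref{eq:pack} are closed under Gromov--Hausdorff convergence. They therefore hold for any limit with probability at least $1-CN^{-\zeta}$. Apply the Borel--Cantelli lemma along $N=2^i$. Almost surely the lower and upper Minkowski dimensions of the limit lie between
\[
\frac{1-\zeta}{1/3+\zeta}\qquad\text{and}\qquad\frac{1+3\zeta}{1/3-\zeta}.
\]
Letting $\zeta\to0$ proves Theorem~\ref{thm:dim}. \qed

\section{The scaling window of percolation}\label{sec:window}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
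Take $c(\gamma)=\eps_*/2$, and write $\eps=\eps_n$ and $t=t_c+\eps$. If $\eps<0$, then \eqref{eq:down} gives $\E|\mathcal C_1|^2\le n\chi(V,t)\le10n/|\eps|$. This proves (a).

Put $\eps'=\max(\eps,n^{-1/3})$. By \eqref{eq:tail} with $j=(\eps')^{-2}$, we have $\E|\mathcal C_1|\le j+C\eps'n\le C\eps'n$. This gives the upper bounds in (b) and (c).

For the lower bounds take $\zeta=1/10$, fix a large $N$, and let $r=(n/N)^{1/3}$. By \eqref{eq:down} and \eqref{eq:up} we have $c/r\le t_c-t_0\le10/r$. In case (b), $t_0\le t$ if $N$ is large. Proposition~\ref{prop:lower} then gives $|\mathcal C_1|\ge cN^{-2/3}n^{2/3}$ with probability at least $1-CN^{-\zeta}$.

In case (c), for large $n$ we have $\max(\eps,3/r)\le\eps_t\le\eps_*$. By Proposition~\ref{prop:growth}, $|S_t|\ge\eps n$ with probability at least $1-C/N$. A cluster $K$ contains a seed with probability at most $800|K|/r^2$. So by \eqref{eq:tail}, the expected number of vertices of $S_t$ in clusters with fewer than $m$ vertices is at most
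\[
Cnr^{-2}\big(\eps m+\sqrt m\big)\le CN^{-\zeta}\eps n
\]
for large $n$. Every cluster with at least $m$ vertices contains $I_x$ for each of its vertices $x$. By Proposition~\ref{prop:upper}, with probability at least $1-C/N$ there are at most $CN^2$ such clusters. Hence $|\mathcal C_1|\ge cN^{-2}\eps n$ with probability at least $1-CN^{-\zeta}$. Since $N$ can be arbitrarily large, the proof is complete.
\end{proof}

\end{document}
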